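\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\cz}{\mathcal{Z}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{Compressed Boundaries and Quasi-Isometry Invariant $\cz$-Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\cz$-structure, boundary, quasi-isometry, right-angled Artin group, CAT(0) cube complex}

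\begin{abstract}
Croke and Kleiner found a right-angled Artin group whose visual boundary is not well defined. We show that this group nevertheless has a boundary, in the sense of Bestvina's $\cz$-structures, to which every quasi-isometry extends as a homeomorphism. More generally, a right-angled Artin group has such a boundary if and only if no two vertices of its defining graph have the same closed star. The boundary comes from a new compactification of CAT(0) cube complexes, based on logarithmic compression, which is natural with respect to all coarse-median preserving quasi-isometries.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a word hyperbolic group. Its Gromov boundary has two basic features. It can be attached to a contractible $G$-complex without changing the homotopy type, even locally, and so it computes $H^*(G;\zz G)$ \cite{bm}. It is also natural: every quasi-isometry extends to it. The visual boundary of a CAT(0) group has the first feature but not the second. Bowers and Ruane \cite{br} gave an equivariant quasi-isometry of the product of a tree and a line which does not extend. Croke and Kleiner \cite{ck}, answering a question of Gromov, showed that
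\[
CK=\langle a,b,c,d\mid [a,b],[b,c],[c,d]\rangle
\]
acts geometrically on CAT(0) spaces whose visual boundaries are not even homeomorphic.

The first feature was axiomatized by Bestvina \cite{bestvina}. We use the form of the definition due to Dranishnikov \cite{dr}, and add the second feature to it.

\begin{definition}
A \emph{$\cz$-structure} on $G$ is a compact absolute retract $\bar X$ with a closed subset $Z$ such that:
\begin{enumerate}
\item $Z$ is a $\cz$-set, that is, some homotopy of $\bar X$ starts at the identity and misses $Z$ at all positive times;
\item $G$ acts geometrically on the proper metric space $X=\bar X-Z$;
\item the translates of each compact subset of $X$ have diameters tending to $0$ in $\bar X$.
\end{enumerate}
For $g_j\in G$ and $z\in Z$, write $g_j\to z$ if $g_jx\to z$ for some, hence every, $x\in X$. The structure is \emph{quasi-isometry invariant} if for every quasi-isometry $f:G\to G$ there is a homeomorphism $\partial f$ of $Z$ such that $g_j\to z$ implies $f(g_j)\to\partial f(z)$.
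\end{definition}

Left translations are quasi-isometries, so such a structure is in particular an $\ce\cz$-structure in the sense of Farrell and Lafont \cite{fl}. The problem left by the example of Croke and Kleiner is whether some other boundary has both features. We state it as follows.

\begin{question}
Which CAT(0) groups admit a quasi-isometry invariant $\cz$-structure? Does $CK$?
\end{question}

Earlier work on this problem keeps one feature and weakens the other. On one side, $\cz$-boundaries of quasi-isometric groups are shape equivalent \cite{bestvina,gm}, and the visual boundaries of $CK$ are equivariantly cell-like equivalent \cite{gmooney}. On the other side are the contracting and Morse boundaries \cite{cs,cordes}, the sublinearly Morse boundaries \cite{qrt}, and the quasi-redirecting boundary \cite{qr}. These are quasi-isometry invariant, but are not $\cz$-boundaries in general. The Morse-type boundaries omit the directions of flats, and the quasi-redirecting boundary of $CK$ is not Hausdorff \cite{qr}.

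We answer the question for all right-angled Artin groups. Call two distinct vertices of a graph \emph{twins} if they have the same closed star. In particular, twins are adjacent.

\begin{Theorem}\label{t:raag}
Let $\Gamma$ be a finite simplicial graph. The right-angled Artin group $A_\Gamma$ admits a quasi-isometry invariant $\cz$-structure if and only if $\Gamma$ has no twins.
\end{Theorem}

The group $CK$ is defined by a path with four vertices, which has no twins. So there is one compact metrizable space which can be attached as a $\cz$-set to each CAT(0) space on which $CK$ acts geometrically, and all quasi-isometries between these spaces extend to it (Corollary \ref{c:swap}).

Our starting point is the compression technique of Guilbault, Moran and Schreve \cite{gms}, which originates in \cite{gmt} and is developed further in \cite{ghp}. They conjugate an action on a product by a radial homeomorphism of one factor. If that homeomorphism is at least logarithmic, linear distortion no longer changes slopes, and the action extends to the join of the boundaries. As they point out, regular trees admit no compressing homeomorphisms. Moreover $CK$ is not a product, so a geodesic has no single slope to be preserved.

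We therefore compress the number of hyperplanes between two points, and leave the space alone. Slopes are replaced by the solutions of an optimization problem, which measures at how many scales a thick family of hyperplanes separates a point from a given half-space. The construction applies to all cube complexes.

\begin{Theorem}\label{t:cube}
Every locally finite, finite-dimensional CAT(0) cube complex $X$ has a compactification $\bar X=X\cup\partial X$ with the following properties.
\begin{enumerate}
\item $\bar X$ is an absolute retract, $\partial X$ is a $\cz$-set, and subsets of $X$ of bounded diameter become small in $\bar X$ as they tend to infinity.
\item Every quasi-isometry $X\to X'$ between such complexes which preserves medians up to bounded error extends to a homeomorphism $\partial X\to\partial X'$.
\end{enumerate}
\end{Theorem}

Quasi-isometries of $CK$ need not preserve medians, as the automorphism $a\mapsto ab$ shows. To prove Theorem \ref{t:raag} we count hyperplanes in several ways and compress the counts at different rates, so that the error made in each count is absorbed by the next. The only substantial outside input is a theorem of Huang \cite{huang}, stated as Theorem \ref{t:huang}.

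\section{CAT(0) cube complexes}

We refer to \cite{bowditch} and \cite[\S2]{huang} for background. Throughout, $X$ is a noncompact, locally finite CAT(0) cube complex of dimension at most $n$. (For compact $X$, Theorem \ref{t:cube} holds with empty boundary.) Unless we say otherwise, we work with the vertex set and its edge-path metric $d$. We write $[x,y]$ for the interval between two vertices and $m(x,y,z)$ for the median. Let $\cw(A,B)$ be the set of hyperplanes separating $A$ from $B$, and $\cc(A)$ the set of those crossing $A$. A \emph{chain} is a set of pairwise disjoint hyperplanes in some $\cw(x,y)$. We use three standard facts.

\begin{itemize}
\item A hyperplane separating $m(x,y,z)$ from $m(x',y',z')$ lies in $\cw(x,x')\cup\cw(y,y')\cup\cw(z,z')$.
\item A nonempty convex set $A$ has a gate map $\pi_A$, with $\cw(x,\pi_Ax)=\cw(x,A)$ and $\cw(\pi_Ax,\pi_Ay)=\cw(x,y)\cap\cc(A)$. If $B$ is also nonempty and convex, then $\cw(A,B)=\cw(a,b)$ for some $a\in A$, $b\in B$.
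\item By Dilworth's theorem, each $\cw(x,y)$ is a union of $n$ chains.
\end{itemize}

Fix a base vertex $o$, and let $\ch$ be the set of half-spaces not containing $o$. We identify these with their hyperplanes, so that $I(x)=\{W\in\ch\mid x\in W\}$ is $\cw(o,x)$. Write $x\le y$ if $I(x)\subseteq I(y)$. A subset of $I(x)$ which is closed under passing to larger members of $\ch$ equals $I(y)$ for some $y\le x$. Two members of $I(x)$ are nested or cross, so a subset of $I(x)$ has at most $n$ minimal and at most $n$ maximal members under inclusion. Each $W\in\ch$ has a least vertex $z_W=\pi_W(o)$, and for $V\in\ch$,
\begin{equation}\label{e:least}
z_W\in V\iff W\subseteq V.
\end{equation}

\begin{definition}
A \emph{gauge of depth $p$} on $X$ is a sequence of monotone, subadditive functions
\[
\#S=|S|_0\ge|S|_1\ge\dots\ge|S|_p\ge0
\]
of a finite set $S$ of hyperplanes. It defines pseudometrics $d_i(x,y)=|\cw(x,y)|_i$, and we set $d_{p+1}=0$. With $a_i=2^{p+1-i}$, the \emph{compressed size} of $S$ is
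\[
\|S\|=\max_{0\le i\le p}\big(\log(1+|S|_i)\big)^{1/a_i}.
\]
\end{definition}

Note that $d_i(A,B)=|\cw(A,B)|_i$ for convex $A$ and $B$. Theorem \ref{t:cube} uses only the gauge of depth $0$, for which $\|S\|=\sqrt{\log(1+\#S)}$. The next lemma says that compression turns multiplicative errors into small additive ones.

\begin{lemma}\label{l:compress}
Let $t,M\ge1$ and $u=(\log M)/t$.
\begin{enumerate}
\item If $1+|S|_i\le M\exp(t^{a_i})$ for all $i$, then $\|S\|\le t+u$. If $1+|S|_i\ge\exp(t^{a_i})/M$ for some $i$, then $\|S\|\ge t-u$.
\item Let $S$ be a union of at most $M$ sets $S_j$. If all $\|S_j\|\le t$, then $\|S\|\le t+u$. If $\|S\|\ge t$, then some $\|S_j\|\ge t-u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\ge2$ we have $(t+u)^a\ge t^a+tu$, and $(t-u)^a\le t^a-tu$ if $u\le t$. This gives (1), and (2) follows by subadditivity.
\end{proof}

The \emph{level} of a vertex is $\lambda(x)=\|I(x)\|$, and we put $k(x)=\lfloor\lambda(x)+\frac12\rfloor$. Both are monotone in $x$, and $k(x)\ge1$ for $x\ne o$. For $W\in\ch$, put $\lambda(W)=\lambda(z_W)$ and $k(W)=k(z_W)$. Only finitely many vertices and half-spaces have level below a given bound.

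\section{$\cz$-structures and compressed boundaries}\label{s:boundary}

Fix a base vertex and a gauge on $X$. A \emph{pair} is $B=(W,V)$ with $V\subseteq W$ in $\ch$. Its \emph{level} is $\lambda(B)=\lambda(V)$ and its \emph{width} is $\omega(B)=\|\cw(X-W,V)\|$. Thus $\omega(B)\le\lambda(B)$. We single out the pairs that are about as wide as they are far away.

\begin{definition}
Let $k\ge1$ be an integer. A pair $B$ is a \emph{slab of index $k$} if $k-\frac12<\omega(B)\le\lambda(B)<k+\frac12$. Its \emph{weight} is
\[
w(B)=\frac2k\min\Big\{\omega(B)-k+\frac12,\ k+\frac12-\lambda(B)\Big\}\le\frac1k.
\]
A \emph{tower} is a finite sequence of slabs $(W_j,V_j)$ with $W_{j+1}\subseteq V_j$ and strictly increasing indices. Its weight is the sum of the weights of its slabs. It \emph{leads to} $x$ if every $V_j$ contains $x$. It is \emph{above} $W\in\ch$ if every $W_j$ lies in $W$ and every index exceeds $k(W)$.

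Let $T_W(x)$ be the largest weight of a tower above $W$ leading to $x$. The empty tower is allowed, so $T_W(x)=0$ if $x\notin W$. We regard every tower as being above $X$, and write $T=T_X$.
\end{definition}

Each $T_W$ is monotone in $x$, and $T_V\le T_W$ if $V\subseteq W$. A slab $(W,V)$ has index $k(V)$, so a tower ending with $(W,V)$ can be continued by any tower above $V$.

The indices of a tower leading to $x$ are at most $k(x)$. Comparison with the harmonic series shows that a tower with indices at most $k$ has weight at most $1+\log k$, and that
\begin{equation}\label{e:upper}
T_W(x)\le\log k(x)-\log k(W)\qquad(x\in W\in\ch).
\end{equation}

\begin{lemma}\label{l:total}
There is a constant $c$ with $\log k(x)-c\le T(x)\le\log k(x)+1$ for all $x\ne o$.
\end{lemma}

\begin{proof}
We need only the lower bound. Put $C=\log(n+1)$.\medskip

\noindent\textsc{Claim.} \emph{If $k$ is a large integer and $\lambda(y)\ge k+1$, then some $W\in I(y)$ satisfies $k<\lambda(W)\le k+C/k$ and $\|\cw(X-W,y)\|\ge k+1-C/k$.}\medskip

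Let $J=\{U\in I(y)\mid\lambda(U)\le k\}$. It is the union of the sets $I(z_U)$ over its minimal members $U$, so $\|J\|\le k+C/k$ by Lemma \ref{l:compress}. The rest of $I(y)$ is the union of the sets $\cw(X-W,y)$ over the maximal members $W$ of $I(y)-J$. So $I(y)$ is covered by at most $n+1$ sets, and one of them has compressed size at least $k+1-C/k$. For large $k$ it is not $J$, and this selects $W$. We have $\lambda(W)>k$ since $W\notin J$, and $\lambda(W)\le k+C/k$ since $I(z_W)\subseteq J\cup\{W\}$. The claim is proved.

Apply the claim to $y=x$ and $k=k(x)-2$, and call the result $V_k$. Then apply it to $z_{V_k}$ and $k-1$ to get $V_{k-1}\supseteq V_k$, and continue down to a fixed large index. Each $(V_{k-1},V_k)$ is a slab of index $k$ and weight $1/k-O(1/k^2)$. These slabs form a tower leading to $x$ of weight $\log k(x)-O(1)$.
\end{proof}

\begin{lemma}\label{l:lip}
If $x$ and $y$ are adjacent and $W\in\ch\cup\{X\}$, then $|e^{T_W(x)}-e^{T_W(y)}|\le e$.
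\end{lemma}

\begin{proof}
Say $I(y)=I(x)\cup\{U\}$, so that $U$ is minimal in $I(y)$. Take a tower realizing $T_W(y)$, which we may assume is nonempty, and let $k$ be its last index. Its half-spaces $V_j$ strictly decrease, so only the last can equal $U$. Deleting the last slab leaves a tower leading to $x$. Hence $0\le T_W(y)-T_W(x)\le1/k$, while $e^{T_W(y)}\le ek$.
\end{proof}

For $W\in\ch$ define
\[
\Phi_W(x)=\frac{e^{T_W(x)}-1}{e^{T(x)}}\in[0,1].
\]
An arbitrary point $x$ of the cube complex determines a probability measure $\mu_x$ on the vertices of the smallest cube containing it, namely the product measure with mean $x$. Extend $T$ and $\Phi_W$ continuously over the cubes by integrating against $\mu_x$.

\begin{definition}
Let $X^+$ be the one-point compactification of the cube complex $X$, and let $\bar X$ be the closure of the graph of $(\Phi_W)_{W\in\ch}$ in $X^+\times[0,1]^{\ch}$. The \emph{compressed boundary} is $\partial X=\bar X-X$.
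\end{definition}

The space $\bar X$ is compact and metrizable. By Lemma \ref{l:lip}, $|\Phi_W(x)-\Phi_W(y)|\le2e^{1-T(x)}$ for adjacent vertices, and $T$ is proper by Lemma \ref{l:total}. So sets of bounded diameter become small near $\partial X$, and each boundary point is a limit of vertices. A sequence of vertices $x_j\to\infty$ converges if and only if the limits
\[
u_z(W)=\lim_{j\to\infty}\big(T_W(x_j)-T(x_j)\big)\in[-\infty,0]
\]
all exist, and the limit point $z$ is determined by $\Phi_W(z)=e^{u_z(W)}$. We set $u_z(X)=0$.

Next we define the maps that will push $\bar X$ off its boundary. For a vertex $x$ and $s\in\rr$, let $q_s(x)$ be the vertex with
\[
I(q_s(x))=\{W\in I(x)\mid T_W(x)\ge s\}.
\]
It increases with $x$, decreases with $s$, and equals $x$ for $s\le0$.

\begin{lemma}\label{l:flow}
Let $s\ge0$, $W\in\ch\cup\{X\}$ and $a=\max\{T_W(x)-s,0\}$. Then
\[
e^a-e\le e^{T_W(q_s(x))}\le e^a.
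\]
\end{lemma}

\begin{proof}
A nonempty tower above $W$ leading to $q_s(x)$ ends in a half-space $V$ with $T_V(x)\ge s$. It can therefore be continued to a tower leading to $x$ with at least $s$ more weight. This is the upper bound.

For the lower bound assume $a,s>0$, and take a tower realizing $T_W(x)=a+s$. Consider its longest initial part of weight at most $a$, and let $k$ be the index of the next slab. The remaining slabs have weight at least $s$, so the initial part leads to $q_s(x)$. Its weight exceeds $a-1/k$, and $a<1+\log k$. Hence $e^{T_W(q_s(x))}\ge e^a(1-1/k)\ge e^a-e$.
\end{proof}

\begin{Theorem}\label{t:zset}
For every gauge, $\partial X$ is a $\cz$-set in $\bar X$, and $\bar X$ is an absolute retract. Thus $(\bar X,\partial X)$ is a $\cz$-structure on any group acting geometrically on $X$.
\end{Theorem}

\begin{proof}
A probability measure on a finite subset of a complete CAT(0) space has a barycenter. It depends continuously on the measure and lies in every closed convex set containing the support \cite{sturm}. For $\tau\ge1$ and any point $x$ of the cube complex, let $s=\max\{T(x)-\tau,0\}$. Define $h_\tau(x)$ to be the barycenter of the distribution of
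\[
q_{s-\theta/\tau}(v),
\]
where $v$ has distribution $\mu_x$ and $\theta$ is independent and uniform in $[0,1]$. This is continuous in $(x,\tau)$, and $h_\tau(x)=x$ when $T(x)\le\tau$.

Suppose $x_j\to z\in\partial X$ and $\tau_j\to\tau$, and let $v_j$ be any vertex in the support of $\mu_{x_j}$. For large $j$, the vertex being averaged corresponds to the set
\[
\{W\in\ch\mid T_W(v_j)-T(x_j)\ge-\tau_j-\theta/\tau_j\}.
\]
Here $T(v_j)-T(x_j)\to0$. By \eqref{e:upper} and Lemma \ref{l:total}, all these sets lie in one finite subset of $\ch$. So for all but finitely many $\theta$ they are eventually equal to $\{W\mid u_z(W)\ge-\tau-\theta/\tau\}$. The distributions therefore converge to a limit depending only on $z$ and $\tau$, and $h$ extends to a continuous map $\bar X\times[1,\infty)\to X$.

We claim that $h_\tau$ tends uniformly to the identity of $\bar X$ as $\tau\to\infty$. By density, it suffices to consider $x\in X$ with $T(x)>\tau$. Let $v_-$ and $v_+$ be the least and greatest vertices in the support of $\mu_x$, and $v$ any vertex in it. The vertices being averaged satisfy
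\[
q_s(v_-)\le y\le q_{s-1/\tau}(v_+).
\]
The vertices $y$ satisfying these inequalities span a convex subcomplex, which must contain $h_\tau(x)$. For each of them, monotonicity and Lemmas \ref{l:lip} and \ref{l:flow} give
\[
e^{T_W(v)-s}-O(1)\le e^{T_W(y)}\le e^{1/\tau}e^{T_W(v)-s}+O(1),
\]
with constants depending only on $n$. Divide by $e^\tau$ and use $s+\tau=T(x)=T(v)+O(e^{-\tau})$ to obtain
\[
e^{T_W(y)-\tau}=e^{T_W(v)-T(v)}+O(1/\tau).
\]
The case $W=X$ shows that $T(y)=\tau+O(1/\tau)$, so both $x$ and $h_\tau(x)$ are near $\infty$ in $X^+$. The general case then gives $\Phi_W(h_\tau(x))=\Phi_W(x)+O(1/\tau)$. This proves the claim, so $\partial X$ is a $\cz$-set.

Finally, a compactification of an absolute retract by a $\cz$-set is an absolute retract, by Hanner's theorem; see \cite[\S3]{gm}.
\end{proof}

\section{Extending quasi-isometries}\label{s:extend}

Let $X$ and $X'$ have base vertices $o,o'$ and gauges of the same depth $p$. We use the same notation in both complexes.

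\begin{definition}\label{d:tame}
A quasi-isometry $f:X\to X'$ is \emph{tame} if there is $K\ge1$ such that, for all $i\le p$ and all vertices $x,y,z$,
\begin{enumerate}
\item[(a)] $d_i(x,y)/K-K\le d_i(fx,fy)\le Kd_i(x,y)+K$, and
\item[(b)] $d_i\big(fm(x,y,z),m(fx,fy,fz)\big)\le K\big(1+d_{i+1}(x,y)+d_{i+1}(y,z)\big)^K$.
\end{enumerate}
\end{definition}

When $p=0$, this says that $f$ preserves medians up to bounded error. Here is our main technical theorem. Together with the results of Section \ref{s:boundary}, it proves Theorem \ref{t:cube}.

\begin{Theorem}\label{t:extend}
For every tame quasi-isometry $f:X\to X'$ there is a homeomorphism $\partial f:\partial X\to\partial X'$ such that $x_j\to z$ implies $f(x_j)\to\partial f(z)$.
\end{Theorem}

In particular, $\partial X$ does not depend on the base vertex. For the proof, fix a quasi-inverse $g$ of $f$. It is also tame, since $d_i\le d$ and the median is $1$-Lipschitz for $d_i$ in each variable. Let $R$ bound $d(fo,o')$, $d(go',o)$, and the distances from $fg$ and $gf$ to the identity. Constants in this section depend only on $f$, $g$ and the two based, gauged complexes, and each lemma applies to $g$ as well as to $f$. By (a) and Lemma \ref{l:compress},
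\begin{equation}\label{e:level}
\lambda(fx)=\lambda(x)+O\big(1/\lambda(x)\big)\qquad\text{as }x\to\infty.
\end{equation}

The first lemma rests on Bowditch's observation that convex hulls are obtained by taking medians a bounded number of times \cite{bowditch}.

\begin{lemma}\label{l:hull}
Let $A\subseteq X$ be convex, with $d_{i+1}$-diameter at most $D$. Then the convex hull of the neighborhood $N_R(fA)$ lies within $d_i$-distance $O((1+D)^K)$ of $fA$.
\end{lemma}

\begin{proof}
Let $y$ lie in the hull, and pick $s_0\in N_R(fA)$. Let $U_1,\dots,U_r$, with $r\le n$, be the minimal half-spaces containing $y$ but not $s_0$. Each $U_j$ contains a point $s_j$ of $N_R(fA)$, since its complement is convex. Put $y_0=s_0$ and $y_j=m(y_{j-1},s_j,y)$. Then $y_j\in[s_0,y]\cap U_1\cap\dots\cap U_j$, so $y_r=y$.

Choose $b_j\in A$ with $d(fb_j,s_j)\le R$. Put $x_0=b_0$ and $x_j=m(x_{j-1},b_j,gy)$, and note that $x_j\in A$. Since $\cw(s_0,y)\subseteq\bigcup_j\cw(s_0,s_j)$, the set $A\cup\{gy\}$ has $d_{i+1}$-diameter $O(1+D)$. So (b) gives
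\[
d_i(fx_j,y_j)\le d_i(fx_{j-1},y_{j-1})+O((1+D)^K),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{l:slab}
There is a constant $C$ such that every slab $B=(W,V)$ in $X$ of sufficiently large index $k$ can be assigned a pair $f_*B=(W',V')$ in $X'$ with the following properties.
\begin{enumerate}
\item $\lambda(f_*B)\le\lambda(B)+C/k$ and $\omega(f_*B)\ge\omega(B)-C/k$. In particular, if $w(B)>2C/k^2$, then $f_*B$ is a slab of index $k$ and weight at least $w(B)-2C/k^2$.
\item Suppose $\lambda(x)\le k^{3/2}$ and $d(y,fx)\le R$. If $x\in V$ then $y\in V'$, and if $y\in W'$ then $x\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega=\omega(B)>k-\frac12$, and choose $i$ with $1+d_i(X-W,V)=\exp(\omega^{a_i})$. Let $\Omega$ be the convex hull of the vertices of level at most $k^{3/2}$. For $y\in\Omega$, each minimal member of $I(y)$ contains such a vertex. So $I(y)$ is covered by $n$ sets of compressed size at most $k^{3/2}$. Since $a_{i+1}=a_i/2$ for $i<p$, and $d_{p+1}=0$, the $d_{i+1}$-diameter of $\Omega$ is at most
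\[
D=2n\exp(k^{3a_i/4}).
\]

The convex sets $A_0=\Omega-W$ and $A_1=\Omega\cap V$ contain $o$ and $z_V$, respectively. Let $A_j'$ be the convex hull of $N_R(fA_j)$. For large $k$, the quantity $(1+D)^K$ is negligible compared with $\exp(\omega^{a_i})$. So (a) and Lemma \ref{l:hull} give
\[
|\cw(A_0',A_1')|_i\ge\exp(\omega^{a_i})/2K.
\]
Hence $\cw(A_0',A_1')$ contains a chain $S$ with $|S|_i\ge\exp(\omega^{a_i})/2Kn$. For each hyperplane of $S$ take the half-space containing $A_1'$. These half-spaces are nested and miss $o'\in A_0'$. Let $W'$ be the largest and $V'$ the smallest.

Property (2) holds because $A_1'\subseteq V'$ and $A_0'\cap W'=\emptyset$. The bound on the width follows from Lemma \ref{l:compress}. The bound on the level follows from \eqref{e:level}, since $f(z_V)\in V'$.
\end{proof}

Property (2) holds only in a limited range, so we can transfer a tower only if its indices have no long gaps. Towers of nearly maximal weight have this property. For an integer $N\ge1$ and $b\ge0$, call a nonempty tower leading to $x$ \emph{$(N,b)$-full} if its indices exceed $N$ and its weight is at least $\log(k(x)/N)-b$.

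\begin{lemma}\label{l:tower}
Let $B_1,\dots,B_r$ be an $(N,b)$-full tower leading to $x$, with indices $k_1<\dots<k_r$.
\begin{enumerate}
\item Consecutive terms of $N,k_1,\dots,k_r,k(x)$ have ratio at most $2e^b$.
\item If $N$ is sufficiently large in terms of $b$, the pairs $f_*B_j=(W_j',V_j')$ satisfy $W_{j+1}'\subseteq V_j'$. Those with $w(B_j)>2C/k_j^2$ form a tower leading to every vertex within $R$ of $fx$. The total loss of weight is at most $2C/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k<l$ are consecutive terms, no index lies strictly between them. So the weight is at most $\log(k(x)/N)-\log(l/(k+1))$. Thus $l\le e^b(k+1)$, which proves (1).

Write $B_j=(W_j,V_j)$, and let $v$ be the least vertex of $W_{j+1}'$. By (1), Lemma \ref{l:slab}(1) and \eqref{e:level}, $\lambda(gv)\le2e^bk_j+O(1)\le k_j^{3/2}$. Apply Lemma \ref{l:slab}(2) to the vertices $gv$ and $v$, first for $B_{j+1}$ and then for $B_j$. We find that $gv\in W_{j+1}\subseteq V_j$, and then that $v\in V_j'$. So $W'_{j+1}\subseteq V_j'$ by \eqref{e:least}. Similarly $\lambda(x)\le k_r^{3/2}$, so $V_r'$ contains $N_R(fx)$. Each slab, whether kept or not, loses at most $2C/k_j^2$, and $\sum_{k>N}k^{-2}\le1/N$.
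\end{proof}

\begin{proof}[Proof of Theorem \ref{t:extend}]
Let $x_j$ and $y_j$ be sequences of vertices converging to the same $z\in\partial X$, and suppose that $fx_j\to\xi$ and $fy_j\to\eta$. We will show that $\xi=\eta$. By compactness, it then follows that $f$ sends all sequences converging to $z$ to sequences converging to one point $\partial f(z)$. A diagonal argument shows that $\partial f$ is continuous. Its inverse is $\partial g$, because sequences at bounded distance have the same limit.

By Lemma \ref{l:total} and \eqref{e:level}, $T\circ f-T$ is bounded. Pass to a subsequence for which $T(fx_j)-T(x_j)\to\alpha$ and $T(fy_j)-T(y_j)\to\beta$.\medskip

\noindent\textsc{Claim.} \emph{If $W$ is $X'$ or a half-space of $X'$ missing $o'$, then $u_\eta(W)+\beta\ge u_\xi(W)+\alpha$.}\medskip

By symmetry, the claim gives equality. The case $W=X'$ then yields $\alpha=\beta$, and hence $u_\xi=u_\eta$, as required.

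To prove the claim we may assume $u_\xi(W)>-\infty$, so that $T_W(fx_j)\ge\log k(fx_j)-O(1)$. Fix a large integer $N$, with $N\ge k(W)$ if $W\neq X'$. All implied constants below are independent of $N$ and $j$.

Take a tower realizing $T_W(fx_j)$. Call its slabs of index at most $N$ the \emph{head}. From the other slabs, discard each one whose weight is at most $4C/k^2$, where $k$ is its index, and call what remains the \emph{tail}. The head has weight at most $1+\log N$ and we have discarded at most $4C/N$. So for large $j$ the tail is $(N,O(1))$-full. By Lemma \ref{l:tower}(1), its first index is $O(N)$. After passing to a subsequence, the head and the first slab $B=(W_0,V_0)$ of the tail do not depend on $j$. If $w_0$ is the weight of the head and $t_j$ is the weight of the tail without $B$, then
\begin{equation}\label{e:split}
T_W(fx_j)\le w_0+t_j+O(1/N),\qquad t_j\ge T(x_j)-\log N-O(1).
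\end{equation}

Apply Lemma \ref{l:tower} to $g$ and the tail. We obtain a tower leading to $x_j$ which begins with the slab $g_*B=(W_1,V_1)$. Hence $T_{V_1}(x_j)\ge t_j-O(1/N)$, and so $u_z(V_1)>-\infty$. Since $x_j$ and $y_j$ have the same limit,
\[
T_{V_1}(y_j)\ge t_j+T(y_j)-T(x_j)-O(1/N)-o(1)\qquad\text{as }j\to\infty.
\]
Continue $g_*B$ by a tower realizing $T_{V_1}(y_j)$. By \eqref{e:split} and Lemma \ref{l:total}, for large $j$ this is an $(N,O(1))$-full tower leading to $y_j$. Apply Lemma \ref{l:tower} to $f$ and this tower. We obtain a tower leading to $fy_j$, with indices greater than $N$ and weight at least $T_{V_1}(y_j)-O(1/N)$, which begins with $f_*g_*B=(W_2,V_2)$.

We check that $W_2\subseteq W_0$. Let $v$ be the least vertex of $W_2$ and $k$ the index of $B$. Both $v$ and $gv$ have level at most $k+O(1)\le k^{3/2}$. Lemma \ref{l:slab}(2) for $f$ gives $gv\in W_1$, and the same statement for $g$ gives $v\in W_0$. So $W_2\subseteq W_0$.

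The head followed by the new tower is therefore a tower above $W$ leading to $fy_j$. By \eqref{e:split},
\[
T_W(fy_j)-T(y_j)\ge T_W(fx_j)-T(x_j)-O(1/N)-o(1).
\]
Letting $j\to\infty$ and then $N\to\infty$ proves the claim.
\end{proof}

\section{Right-angled Artin groups without twins}

Let $\Gamma$ be a nonempty finite simplicial graph, and let $X$ be the universal cover of the Salvetti complex of $A_\Gamma$. Its vertex set is $A_\Gamma$. We identify full subgraphs of $\Gamma$ with their vertex sets, and write $\Lambda^\perp$ for the set of vertices adjacent to every vertex of $\Lambda$. Hyperplanes are labeled by vertices of $\Gamma$, and hyperplanes which cross have adjacent labels. A \emph{coset of type $\Lambda$} is a set $gA_\Lambda$; it is convex. We need the following standard facts about cosets $P,Q$ of types $\Lambda,\Delta$ (see \cite[\S\S2.3, 3.1]{huang}).

\begin{enumerate}
\item[(R1)] $\pi_P(Q)$ is a coset, of type contained in $\Lambda\cap\Delta$, and $\cc(\pi_PQ)=\cc(P)\cap\cc(Q)$. For $r\ge d(P,Q)$, it is within Hausdorff distance $2r$ of $N_r(P)\cap N_r(Q)$.
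\item[(R2)] $P$ lies in a bounded neighborhood of $Q$ if and only if $\cc(P)\subseteq\cc(Q)$. In that case $\Lambda\subseteq\Delta$. If moreover $\Lambda=\Delta$, then $\cc(P)=\cc(Q)$, and we call $P$ and $Q$ \emph{parallel}.
\item[(R3)] The union of the cosets parallel to $gA_\Lambda$ is $gA_{\Lambda\cup\Lambda^\perp}$.
\end{enumerate}

Following Huang, call $\Lambda$ \emph{stable} if every quasi-isometry $X\to X$ takes $A_\Lambda$ to within bounded Hausdorff distance of a coset, with a bound depending only on $\Gamma$ and the quasi-isometry constants. The same bound then holds for all cosets of type $\Lambda$, and we call these stable too. The sets $\emptyset$ and $\Gamma$ are stable.

\begin{Theorem}[{Huang \cite[Lemma 3.32]{huang}}]\label{t:huang}
For each vertex $a$ of a finite simplicial graph $\Gamma$, the set $\Gamma_a=\{b\in\Gamma\mid\lk(a)\subseteq\st(b)\}$ is stable.
\end{Theorem}

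The \emph{rank} of a stable set $\Lambda$, and of its cosets, is the largest $r$ for which there are stable sets $\emptyset=\Lambda_0\subsetneq\dots\subsetneq\Lambda_r=\Lambda$. The following closure properties are also essentially contained in \cite[\S3]{huang}.

\begin{lemma}\label{l:stable}
Let $P$ and $Q$ be stable cosets, with $P$ of type $\Lambda$.
\begin{enumerate}
\item If $f$ is a quasi-isometry of $X$, then any coset $P'$ at finite Hausdorff distance from $fP$ is stable and has the same rank as $P$.
\item $\pi_P(Q)$ is stable. In particular, intersections of stable subsets of $\Gamma$ are stable.
\item $\Lambda\cup\Lambda^\perp$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
For any quasi-isometry $h$, the set $hP'$ is uniformly close to $hfP$, so $P'$ is stable. By (R2), $f$ takes a strictly increasing sequence of stable cosets to cosets of strictly increasing types. So $f$ does not lower rank, and neither does its quasi-inverse. This proves (1). By (R1), $\pi_P(Q)$ is the coarse intersection of $P$ and $Q$. By (R3), $A_{\Lambda\cup\Lambda^\perp}$ is the union of the cosets at finite Hausdorff distance from $A_\Lambda$. A quasi-isometry and its quasi-inverse respect both descriptions with uniform constants, which gives (2) and (3).
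\end{proof}

\begin{definition}
Let $p$ be the rank of $\Gamma$. For $0\le i\le p$, let $|S|_i$ be the least number of sets needed to cover $S$, where each set is a single hyperplane or is $\cc(P)$ for a stable coset $P$ of rank at most $i$. We call this the \emph{stable gauge}.
\end{definition}

The next lemma shows that $d_i$ is comparable to the metric obtained by coning off the stable cosets of rank at most $i$. Coning off in stages in this way is modeled on the factor systems of Behrstock, Hagen and Sisto \cite{bhs}. An \emph{$i$-piece} is a single edge, or a nontrivial path in a stable coset of rank at most $i$.

\begin{lemma}\label{l:pieces}
Any two vertices $x,y$ are joined by a geodesic which is a concatenation of at most $\#\Gamma\cdot d_i(x,y)$ $i$-pieces.
\end{lemma}

\begin{proof}
Fix a cover of $\cw(x,y)$ realizing $d_i(x,y)$, and start at $x$. At each stage, choose a hyperplane that can be crossed next on the way to $y$, and a member $\cc$ of the cover containing it. Move toward $y$ across hyperplanes of $\cc$ for as long as possible. The resulting path is an $i$-piece: if $\cc=\cc(P)$, it lies in a coset of the same type as $P$. It remains to show that $\cc=\cc(P)$ is chosen at most $\#\Gamma$ times.

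Let $v$ be the end of a piece belonging to $\cc$. Suppose that $H$, with label $a$, is the next member of $\cc$ crossed by our geodesic. It suffices to show that no $H_0\in\cc$ with label $a$ was crossed before $v$.

Suppose one was. The vertex $v$ is not in the carrier of $H$. Let $H_1$ be the last hyperplane crossed by some geodesic from $v$ to its gate in that carrier. Then $H_1$ and $H$ are disjoint and are dual to edges with a common vertex, so the label of $H_1$ is not adjacent to $a$. Hence $H_1$ is also disjoint from $H_0$. Our geodesic crosses $H_1$ after $v$ and before $H$, so $H_1$ separates $H_0$ from $H$. Both of these cross $P$, so $H_1\in\cc$. This contradicts the choice of $H$.
\end{proof}

\begin{Proposition}\label{p:tame}
If $\Gamma$ has no twins, every quasi-isometry $f:X\to X$ is tame for the stable gauge.
\end{Proposition}

\begin{proof}
Implied constants depend only on $f$ and $\Gamma$. For a stable coset $P$, let $P'$ denote a coset at Hausdorff distance $O(1)$ from $fP$. By Lemma \ref{l:stable}, $P'$ is stable of the same rank, and every stable coset arises in this way.

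The endpoints of an $i$-piece have images at $d_i$-distance $O(1)$. So Lemma \ref{l:pieces}, applied to $f$ and a quasi-inverse, gives condition (a) of Definition \ref{d:tame}. Condition (b) is trivial for $i=p$, since $d_p\le1$. Fix $i<p$. In the first two steps, $P$ is a stable coset of rank $i+1$ and $\varphi=\pi_{P'}\circ f$. Note that $\varphi$ is within $O(1)$ of $f$ on $P$.\medskip

\noindent\textbf{Step 1.} \emph{For every vertex $x$, $d_i(\varphi x,\varphi\pi_Px)=O(d_{i+1}(x,P))$.}\medskip

Join $x$ to $\pi_Px$ by a geodesic made of $O(d_{i+1}(x,P))$ $(i+1)$-pieces. It suffices to show that the endpoints of each piece have $\varphi$-images at $d_i$-distance $O(1)$. This is clear for an edge. Otherwise the piece lies in a stable coset $Q$ of rank at most $i+1$. It crosses no member of $\cc(P)$, so $Q$ is not parallel to $P$, and $Q'$ is not parallel to $P'$. If the stable coset $\pi_{P'}(Q')$ had rank $i+1$, it would have the same type as both $P'$ and $Q'$, and would be parallel to both. So it has rank at most $i$. The $\varphi$-image of the piece lies within $O(1)$ of this coset, which completes Step 1.\medskip

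\noindent\textbf{Step 2.} \emph{If $x,y\in P$ and $v\in[x,y]$, then $|\cw(\varphi v,\{\varphi x,\varphi y\})|_i=O(1)$.}\medskip

Let $\Lambda$ be the type of $P'$. Fix $a\in\Lambda$, and let $S_a$ consist of the hyperplanes in question with label $a$. It suffices to bound $|S_a|_i$. By Theorem \ref{t:huang} and Lemma \ref{l:stable}, the sets
\[
\Delta=\Lambda\cap\Gamma_a\qquad\text{and}\qquad\Sigma=\Lambda\cap(\Delta\cup\Delta^\perp)
\]
are stable. A neighbor of $a$ lies in the star of every vertex of $\Delta$, so $L=\Lambda\cap\lk(a)$ is contained in $\Sigma$. Recall that proper stable subsets of $\Lambda$ have rank at most $i$.

If $\Sigma=\Lambda$ and $\Delta\ne\Lambda$, then $A_\Lambda=A_\Delta\times A_{\Lambda-\Delta}$. All of $S_a$ crosses one coset of type $\Delta$, so $|S_a|_i\le1$.

In the remaining cases, we claim that cosets of type $L$ have $d_i$-diameter at most $\#\Gamma$. This is clear if $\Sigma\ne\Lambda$. Otherwise $\Delta=\Lambda$, and every $b\in L$ satisfies $\st(a)\subseteq\st(b)$. In particular, $L$ is a clique. Since $a$ and $b$ are not twins, $a\notin\Gamma_b$. So $b$ lies in the proper stable subset $\Lambda\cap\Gamma_b$ of $\Lambda$. The hyperplanes with label $b$ that cross a coset of the abelian group $A_L$ all cross a single coset of $\langle b\rangle$, and hence a single stable coset of rank at most $i$. This proves the claim.

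We finish with a bottleneck argument, as in Hagen's work on the contact graph \cite{hagen}. The set $S_a$ is a chain, which we may assume is nonempty. Let $H$ be its member farthest from $\varphi v$. The edges of $P'$ dual to $H$ begin in a single coset of type $L$, so their union $E$ has $d_i$-diameter $O(1)$. Following the $\varphi$-images of geodesics from $v$ to $x$ and to $y$, we find $x_1\in[v,x]$ and $y_1\in[v,y]$ whose images lie beyond $H$ and within $O(1)$ of $E$. Thus $d_i(\varphi x_1,\varphi y_1)=O(1)$, and (a) gives $d_i(x_1,y_1)=O(1)$. Since $v\in[x_1,y_1]$, we have $d_i(v,x_1)=O(1)$, so $d_i(\varphi v,\varphi x_1)=O(1)$. As $S_a\subseteq\cw(\varphi v,\varphi x_1)$, Step 2 is complete.\medskip

\noindent\textbf{Step 3.} \emph{Let $v\in[x,y]$ and $D=1+d_{i+1}(x,y)$. Then $S=\cw(fv,\{fx,fy\})$ has $|S|_i=O(D^2)$.}\medskip

Join $fv$ to $fx$ by a geodesic made of $O(D)$ $(i+1)$-pieces. It crosses all of $S$, and each $i$-piece contributes at most $1$ to $|S|_i$. Any other piece lies in a stable coset $P'$ of rank $i+1$. Let $P$ and $\varphi$ correspond to $P'$ as above. Since $P'$ meets $[fv,fx]$, condition (a) shows that $x$, $v$ and $y$ are within $d_{i+1}$-distance $O(D)$ of $P$. Now
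\[
S\cap\cc(P')=\cw(\varphi v,\{\varphi x,\varphi y\})\subseteq\cw(\varphi\pi_Pv,\{\varphi\pi_Px,\varphi\pi_Py\})\ \cup\bigcup_{u\in\{x,v,y\}}\cw(\varphi u,\varphi\pi_Pu),
\]
and $\pi_Pv\in[\pi_Px,\pi_Py]$. Steps 1 and 2 give $|S\cap\cc(P')|_i=O(D)$. Summing over the pieces completes Step 3.\medskip

Finally, let $v=m(x,y,z)$. A hyperplane separating $fv$ from $m(fx,fy,fz)$ separates $fv$ from two of $fx,fy,fz$. Three applications of Step 3 prove (b).
\end{proof}

Theorems \ref{t:zset} and \ref{t:extend} and Proposition \ref{p:tame} show that $(\bar X,\partial X)$ is a quasi-isometry invariant $\cz$-structure on $A_\Gamma$ when $\Gamma$ has no twins. This is one direction of Theorem \ref{t:raag}.

To pass to other spaces we use boundary swapping \cite[Theorem 1.4 and its proof]{gm}. Suppose that $G$ has a $\cz$-structure with boundary $Z$, that $\psi:H\to G$ is a quasi-isometry, and that $H$ acts geometrically on a proper metric absolute retract $Y$. Then $Y\cup Z$ can be topologized as a $\cz$-structure on $H$ in which $h_j\to z$ if and only if $\psi(h_j)\to z$. This preserves quasi-isometry invariance, so we have the following.

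\begin{corollary}\label{c:swap}
Suppose $\Gamma$ has no twins. If a group quasi-isometric to $A_\Gamma$ acts geometrically on a proper metric absolute retract $Y$, then $Y\cup\partial X$ is a quasi-isometry invariant $\cz$-structure on that group. Every quasi-isometry between two such groups extends to a homeomorphism of their boundaries. In particular, this applies to every proper CAT(0) space on which $CK$ acts geometrically.
\end{corollary}

\section{Groups with no invariant boundary}

The other direction of Theorem \ref{t:raag} comes from the familiar logarithmic spirals in the plane.

\begin{Theorem}
If $\Gamma$ has twins, then no $\cz$-structure on $A_\Gamma$ is quasi-isometry invariant.
\end{Theorem}

\begin{proof}
Suppose there is one. By boundary swapping, we may assume it is a compactification $\hat X=X\cup Z$ of the universal cover $X$ of the Salvetti complex. Give $\hat X$ a metric $\hat d$.

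Let $E\cong\zz^2$ be generated by a pair of twins. Then $A_\Gamma$ is a graph product of $E$ and infinite cyclic groups. Each element is a reduced word in these vertex groups, uniquely up to interchanging commuting syllables \cite{green}. So a bijection $\sigma$ of $E$ fixing the identity induces a bijection $\sigma_*$ of $A_\Gamma$, obtained by applying $\sigma$ to every $E$-syllable. Right multiplication by a generator alters, creates or deletes only one syllable, which can be placed last. Hence $\sigma_*$ is bi-Lipschitz whenever $\sigma$ is.

Choose a maximal clique containing the twins. It generates a subgroup $E\times\zz^q$, which spans a flat $\rr^2\times\rr^q$ in $X$. Write $|\cdot|$ for the maximum norm on $\rr^2$.\medskip

\noindent\textsc{Claim.} \emph{If $(u_j,w_j)$ and $(u_j',w_j)$ tend to infinity in $E\times\zz^q$ and $|u_j|=|u_j'|$, then their $\hat d$-distance tends to $0$.}\medskip

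If not, we may assume that the two sequences converge to distinct points of $Z$. Sequences at bounded distance have the same limit, so $r_j=|u_j|$ is unbounded, and we may assume $r_{j+1}\ge2r_j>0$. The lattice points of norm $r$ form a cycle of length $8r$. Let $\sigma$ rotate this cycle by $s(r)$ steps, where $s$ is chosen as follows. Put $s(0)=0$, and $s(r_j)=0$ for even $j$. For odd $j$, choose $0\le s(r_j)<8r_j$ so that $\sigma(u_j)=u_j'$. In between, interpolate linearly and round down. Then $s$ is Lipschitz and $s(r)\le8r$, so the fraction of a turn $s(r)/8r$ changes by $O(1/r)$ from $r$ to $r+1$. Thus $\sigma$ and $\sigma^{-1}$ are Lipschitz. But $\sigma_*$ takes the convergent sequence $(u_j,w_j)$ to a sequence with two limit points. This contradiction proves the claim.

Let $S_r$ be the boundary of the cube $[-r,r]^{q+2}$ in the flat, let $\iota:S_r\to X$ be the inclusion, and define $\kappa:S_r\to X$ by $\kappa(u,w)=((|u|,0),w)$. By the claim, $\sup\hat d(\iota,\kappa)\to0$ as $r\to\infty$. Let $x_0$ be the center of $[0,1]^{q+2}$. Since $\hat X$ is a compact absolute retract, sufficiently close maps into it are homotopic by a small homotopy. So for large $r$, the maps $\iota$ and $\kappa$ are homotopic in $\hat X-\{x_0\}$. Since $Z$ is a $\cz$-set, they are homotopic in $X-\{x_0\}$. The image of $\kappa$ lies in a coordinate hyperplane of the flat, which is contractible and misses $x_0$. Hence $\iota$ is null-homotopic in $X-\{x_0\}$.

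On the other hand, the clique is maximal, so the interior of $[0,1]^{q+2}$ is open in $X$. Therefore $[-r,r]^{q+2}$ represents a generator of $H_{q+2}(X,X-\{x_0\})\cong\zz$. As $X$ is contractible, its boundary $S_r$ is nonzero in $H_{q+1}(X-\{x_0\})$. This is a contradiction.
\end{proof}

\section{Some open questions}

We used the theory of right-angled Artin groups only to find a gauge for which all quasi-isometries are tame. Other cubulated groups may have such gauges.

\begin{question}
Which right-angled Coxeter groups admit quasi-isometry invariant $\cz$-structures?
\end{question}

The spirals of the last section do not come from automorphisms, and all automorphisms of $\zz^2$ extend to its visual boundary. So twins need not obstruct a weaker form of invariance.

\begin{question}
Does every right-angled Artin group have a $\cz$-structure to which all of its automorphisms extend?
\end{question}

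Finally, the stable gauge depends on $\Gamma$, and we have made no attempt to describe the topology of the resulting boundaries.

\begin{question}
Can two quasi-isometry invariant $\cz$-structures on $CK$ have boundaries that are not homeomorphic?
\end{question}

\end{document}
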